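\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm}{Surface Rationality Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\HH{\mathbb H^2}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\LL{\mathcal L}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\scl{\textnormal{scl}}
\def\Fill{\textnormal{fill}}
\def\ex{\textnormal{ex}}
\def\cx{\textnormal{cx}}
\def\eu{\textnormal{eu}}
\def\err{\textnormal{err}}
\def\slack{\textnormal{slack}}
\def\depth{\textnormal{depth}}
\def\til{\widetilde}

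\begin{document}

\title{Stable commutator length is rational in closed surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the fundamental group of a closed orientable surface of genus at least two. We prove that the stable commutator length norm on $B_1^H(G)$ is piecewise rational linear, that every rational chain bounds an extremal surface, and that the norm can be computed exactly. Piecewise rational linearity follows for all finitely generated Fuchsian groups.

The main step is to show that an efficient surface stays within a bounded distance of its boundary, apart from a negligible set. The proof uses random walks and harmonic quasimorphisms.
\end{abstract}

\maketitle

\section{Introduction}

The Rationality Theorem of Calegari \cite{Cal_rational} computes stable commutator length ($\scl$) in a free group by a finite linear program. Closed surface groups are the natural next case. For these groups it has remained open whether $\scl$ is rational, and whether extremal surfaces exist; see \cite{FM} for a discussion. This paper settles both questions.

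Our results are these:
\begin{enumerate}
\item In a closed orientable hyperbolic surface group, $\scl$ is rational on the commutator subgroup, and is always realized by an extremal surface.
\item The unit ball of the $\scl$ norm of such a group meets each finite dimensional rational subspace in a finite sided rational polyhedron, and an algorithm finds this polyhedron.
\item The function $\scl$ is piecewise rational linear for every finitely generated Fuchsian group, and for the fundamental group of every closed $3$-manifold with $\HH\times\R$ geometry.
\end{enumerate}
Finitely generated free groups are retracts of surface groups, so (1) and (2) contain Calegari's theorem.

\medskip

That theorem has previously been extended to free products of abelian groups \cite{Cal_sails, Walker}, to amalgams of free abelian groups \cite{Susse}, to free products of groups in which $\scl$ vanishes \cite{Chen_free}, and by Chen \cite{Chen_graphs} to a class of graphs of groups that includes the Baumslag--Solitar groups. In all these cases $\scl$ vanishes on the vertex groups of the splitting, and closed hyperbolic surface groups are not covered.

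For a closed surface, the closest earlier result concerns chains that do not fill the surface. Calegari \cite[Example~4.51]{Cal_book} proved rationality for these, and Forester and Malestein \cite{FM} gave another proof, with extremal surfaces. Marchand \cite{Marchand} proved isometric embedding theorems for subsurfaces. Calegari \cite{Cal_faces} also constructed immersed surfaces that are optimal in their own relative homology classes, but $\scl$ is an infimum over infinitely many such classes. We make no assumption on the chain.

\medskip

Here is the idea of the proof. A surface mapping efficiently to a graph is thin, and so it is made from finitely many kinds of pieces. A surface $S$ mapping to a closed surface might instead contain enormous immersed disks. We show that this does not happen, except on a negligible set, when $S$ is nearly extremal.

By duality there is an invariant cocycle $c$ with $|c|\le 1$ that nearly agrees with the cyclic order on the boundary of the universal cover $\til S$. This bounds the variation of the functions $c(x,x',\cdot)$ around $\partial\til S$. We arrange for $c$ to be harmonic, and carry the bound to the middle of a large disk by running random walks until they hit $\partial\til S$. On the other hand, a harmonic cocycle that obeys such a bound around the circle at infinity must be a multiple of the Euler cocycle. This is impossible, because $c$ is a nonzero coboundary. A compactness argument makes the resulting bound on the size of disks uniform over all chains carried by a given multicurve, and polyhedrality follows.

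Several of the tools are borrowed. The description of $\scl$ as a filling norm, and its duality theory, go back to Bavard \cite{Bavard}. Harmonic representatives of quasimorphisms are due to Burger--Monod \cite{BM} and Bj\"orklund--Hartnick \cite{BH}. Diamond moves on diagrams come from \cite{CH}, and normal forms related to ours appear in \cite{FM, Marchand}.

\medskip

In \S~\ref{background} we set up the duality and recall what we need about random walks. In \S~\ref{surface} we prove the first three parts of the following theorem, and apply it to other groups. The last part is proved in \S~\ref{algorithm}.

\begin{mainthm}
Let $G$ be the fundamental group of a closed orientable surface of genus at least $2$.
\begin{enumerate}
\item Every element of $[G,G]$ has rational stable commutator length.
\item Every nontrivial element of $[G,G]$, and every nonzero rational chain in $B_1^H(G)$, admits an extremal surface.
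\item On each finite dimensional rational subspace of $B_1^H(G)$, the norm $\scl$ is the maximum of finitely many rational linear functions.
\item An algorithm computes these functions from a rational basis of the subspace.
\end{enumerate}
\end{mainthm}

\section{Background}\label{background}

Let $\Sigma$ be a closed orientable surface of genus at least $2$. Give $G=\pi_1(\Sigma)$ its standard presentation, whose relator $r$ is a product of commutators. Let $\LL$ be the set of generators and their inverses, which we call \emph{letters}, and put $d=|\LL|\ge 8$. Each letter occurs exactly once in $r$. We realize $\Sigma$ as a regular hyperbolic $d$-gon with angles $2\pi/d$ and with its sides identified. Then $G$ is the vertex set of a tiling of $\HH$ whose $1$-skeleton is the Cayley graph. Word length is denoted $|g|$.

\subsection{Stable commutator length}

Recall that $B_1^H(G)$ is the space of null-homologous real linear combinations of elements of $G$, modulo the relations $g^n=ng$ and $hgh^{-1}=g$. Call nontrivial elements $g_1,\dots,g_m$ \emph{independent} if their closed geodesics have distinct images in $\Sigma$. Using the relations, any finite set of chains can be written in terms of one independent family.

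\begin{notation}
Fix independent elements $g_1,\dots,g_m$, and words $\gamma_i$ of length $\ell_i$ representing them. Let $\Gamma$ be a disjoint union of $m$ oriented circles, the $i$th of which is subdivided into $\ell_i$ edges and labeled by $\gamma_i$. Let $Q$ be the vertex set of $\Gamma$. Put
$$K=\Big\{t\in\R_{\ge0}^m : \sum t_i[g_i]=0\text{ in }H_1(\Sigma;\R)\Big\},$$
and assume $K\neq 0$. For $t\in K$ write $\ell(t)=\sum t_i\ell_i$ and $\scl(t)=\scl(\sum t_ig_i)$.
\end{notation}

Let $t\in K$ be integral and nonzero. An \emph{admissible surface of degree $n$} for $t$ is a compact oriented surface $S$ with no closed components, together with a map $S\to\Sigma$ whose restriction to $\partial S$ factors through an orientation-preserving covering $\partial S\to\Gamma$ of degree $nt_i$ over the $i$th circle. No component of $S$ is a disk, because $G$ is torsion-free. By \cite[\S~2]{Cal_rational},
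\begin{equation}\label{scl_def}
\scl(t)=\inf_S\frac{-\chi(S)}{2n}.
\end{equation}
A surface attaining the infimum is \emph{extremal}. The function $\scl$ is homogeneous and continuous on $K$.

\begin{lemma}\label{sigma}
One can compute a rational $\sigma>0$ with $\scl(t)\ge\sigma\ell(t)$ for all $t\in K$.
\end{lemma}
\begin{proof}
The geodesics have algebraic coordinates and distinct images. So for each $i$ we can find a small disk that meets their union in a single arc of the $i$th geodesic. Bump forms in these disks give an explicit $1$-form $\theta$ whose integral over the geodesic of $g_i$ is at least $\ell_i$. Integration of $\theta$ over closed geodesics is a homogeneous quasimorphism of defect at most $2\pi\|d\theta\|_\infty$, by Barge--Ghys \cite{BG}. Bavard duality for chains \cite[\S~2.4]{Cal_rational} gives $\scl(t)\ge\ell(t)/(4\pi\|d\theta\|_\infty)$.
\end{proof}

\subsection{Triangles and potentials}

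Let $X=G\times Q$, with $G$ acting on the first factor by left multiplication. An \emph{arc} is a $G$-orbit of ordered pairs in $X$, and a \emph{triangle} is a $G$-orbit of ordered triples. Let $A$ be the real vector space spanned by the arcs, subject to $(x,y)=-(y,x)$. Define
$$\partial(x,y,z)=(x,y)+(y,z)+(z,x)\in A.$$
An edge of $\Gamma$ from $q$ to $q'$ with label $a$ determines the arc $((1,q),(a,q'))$. These arcs are distinct, and none is the reverse of itself or of another. Let $[\gamma_i]\in A$ be the sum of the edges of the $i$th circle, and put $[t]=\sum t_i[\gamma_i]$.

A \emph{weight} $\omega$ is a finite non-negative combination of triangles, and $|\omega|$ is the sum of its coefficients. Define
$$\Fill(t)=\inf\{|\omega| : \partial\omega=[t]\}.$$

A \emph{marked surface} is a compact oriented surface $S$ without closed components, with a map to $\Sigma$, and with finitely many marked points on $\partial S$. Each marked point maps to the vertex of $\Sigma$ and carries a label in $Q$. We require at least one marked point on each boundary circle, and at least three on each disk component. Write $M(S)$ for their number. An admissible surface is marked by the preimage of $Q$, so that $M(S)=n\ell(t)$.

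Write $\til S$ for the universal cover of a component of $S$. A lift $\til S\to\HH$ assigns an element of $X$ to each marked point of $\til S$, and we use the same symbol for both. In this way a path between marked points of $S$ determines an arc. Let $[\partial S]\in A$ be the sum of the arcs between consecutive marked points. A triangulation of $S$ whose vertices are the marked points has $M(S)-2\chi(S)$ triangles, and gives a weight with boundary $[\partial S]$.

\begin{lemma}\label{fill}
For nonzero integral $t\in K$ we have $\Fill(t)=4\,\scl(t)+\ell(t)$. If the infimum defining $\Fill(t)$ is attained, then $t$ has an extremal surface.
\end{lemma}
\begin{proof}
Triangulating admissible surfaces shows that $\Fill(t)\le4\,\scl(t)+\ell(t)$.

Conversely let $\partial\omega=[t]$. By linear programming on the support of $\omega$, we may make $\omega$ rational without increasing $|\omega|$. Choose $n$ so that $n\omega$ has even integer coefficients, and take that many copies of each triangle. Among their sides, set aside $nt_i$ copies of each edge of the $i$th circle. The other sides can be glued in mutually reverse pairs. The result maps to $\Sigma$, with a side $((g,q),(g',q'))$ going to a loop representing $g^{-1}g'$. The gluing respects labels in $Q$, so the boundary covers $\Gamma$. After discarding closed components we have an admissible surface $S$ of degree $n$. If it has $k$ interior vertices, it has $n\ell(t)-2\chi(S)+2k$ triangles. Hence $\ell(t)-2\chi(S)/n\le|\omega|$, which proves both claims.
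\end{proof}

\begin{definition}
A \emph{potential} on a $G$-set is a $G$-invariant antisymmetric real function $V$ of two variables whose coboundary
$$c(x,y,z)=V(x,y)+V(y,z)+V(z,x)$$
satisfies $|c|\le1$. A potential on $X$ defines a linear functional on $A$. It \emph{calibrates} $t$ if $V([t])=\Fill(t)$.
\end{definition}

Reversing a triangle negates its boundary, so the infimal mass of a filling is a seminorm on the span of the boundaries of triangles. By the Hahn--Banach theorem, every nonzero integral $t\in K$ is calibrated by some potential. The function $c$ is alternating, and satisfies the cocycle identity
\begin{equation}\label{cocycle}
c(x,x',y)-c(x,x',y')=c(x',y,y')-c(x,y,y').
\end{equation}

Given $V$, define the \emph{excess} of a marked surface by
$$\ex(S)=M(S)-2\chi(S)-V([\partial S]).$$
This is the sum of $1-c$ over the triangles of any triangulation as above, so $\ex(S)\ge0$. If $V$ calibrates $t$ and $S$ is admissible of degree $n$ for $t$, then
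\begin{equation}\label{excess}
\ex(S)=-2\chi(S)-4n\,\scl(t).
\end{equation}

The surface $\til S$ is an increasing union of disks made of finitely many triangles, so its marked points are cyclically ordered. A \emph{polygon} is a sequence $P=(y_1,\dots,y_N)$ of $N\ge3$ distinct marked points of $\til S$ in positive cyclic order. With indices mod $N$, put
$$\slack(P)=N-2-\sum_iV(y_i,y_{i+1}).$$
This is the sum of $1-c$ over the triangles of any triangulation of $P$, so it lies in $[0,2N]$.

\begin{lemma}\label{disjoint}
Let $S$ be a marked surface without disk components. Suppose the polygons $P_j$ are the vertex sets of polygonal disks in $\til S$ that project to embedded disks in $S$ with disjoint interiors. Then $\sum_j\slack(P_j)\le\ex(S)$.
\end{lemma}
\begin{proof}
Identify parallel sides with each other, and push sides parallel to boundary edges onto those edges. The resulting system of arcs extends to a triangulation of $S$. Each disk becomes a union of triangles, and no triangle is used twice.
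\end{proof}

\subsection{Random walks and harmonic potentials}

Let $w_k$ be the product of the first $k$ terms in a sequence of independent uniformly distributed letters. The \emph{random walk from $x\in G$} is the sequence $xw_k$. A function $h$ on $G$ is \emph{harmonic} if $h(x)=\frac1d\sum_{a\in\LL}h(xa)$ for all $x$. We use the following case of a theorem of Kaimanovich.

\begin{theorem}[{\cite[Theorems 2.4 and 7.7]{Kaimanovich}}]\label{poisson}
Almost surely $w_k$ converges to a point $w_\infty$ of $S^1=\partial\HH$. The law $\nu$ of $w_\infty$ has no atoms, and is the only probability measure on $S^1$ with $\nu=\frac1d\sum_{a\in\LL}a\nu$. Every bounded harmonic function has the form $h(x)=\int f\,d(x\nu)$ for a unique $f\in L^\infty(\nu)$, and $h(w_k)\to f(w_\infty)$ almost surely.
\end{theorem}

We call $f$ the \emph{boundary function} of $h$. The equation for $\nu$ shows that $G$ preserves its null sets. Since $G$ acts minimally on $S^1$, the measure $\nu$ has full support.

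\begin{lemma}\label{escape}
There is an integer $\lambda$, depending only on $G$, with the following property. Let $N\ge3$, and let $z\in G$ lie in a half-plane $H\subset\HH$ at distance more than $\lambda N$ from $\partial H$. Then the random walk from $z$ leaves $H$ with probability at most $N^{-2}$.
\end{lemma}
\begin{proof}
Since $G$ is not amenable, Kesten's theorem \cite{Kesten} gives $\rho<1$ with $\P(w_k=g)\le\rho^k$ for all $g$ and $k$. So the probability of ever visiting a given vertex decays exponentially in its distance from $z$. A walk that leaves $H$ visits a vertex within one edge length of the geodesic $\partial H$. There are $O(j)$ such vertices within distance $j$ of $z$. Summing, the probability of leaving $H$ decays exponentially in the distance from $z$ to $\partial H$.
\end{proof}

The next lemma is a version of the construction of harmonic representatives in \cite{BM, BH}. We need to keep the original potential alongside the harmonic one, so we work on the $G$-set $X\sqcup G$.

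\begin{lemma}\label{extension}
Every potential $V$ on $X$ extends to a potential on $X\sqcup G$ such that $c(\cdot,u,v)$ is harmonic on $G$ for all $u,v\in X\sqcup G$.
\end{lemma}
\begin{proof}
Extend $V$ and $c$ multilinearly to finitely supported probability measures on $X$, and fix $q_0\in Q$. For $u\in G$ let $u^*=(u,q_0)$, and let $u_j$ be the law of $(uw_k,q_0)$ with $k$ uniform in $\{0,\dots,j-1\}$. For $u\in X$ let $u^*=u_j=u$. Define
$$V_j(u,v)=V(u^*,u_j)+V(u_j,v_j)+V(v_j,v^*).$$
This is invariant and antisymmetric, it extends $V$, and its coboundary at $(u,v,w)$ is $c(u_j,v_j,w_j)$. So it is a potential. Since $|V_j(u,v)-V(u^*,v^*)|\le2$, a subsequence converges pointwise. For $x\in G$, the measures $x_j$ and $\frac1d\sum_a(xa)_j$ differ by at most $2/j$ in $\ell^1$. Hence the limit has the required harmonicity.
\end{proof}

\section{Surface groups}\label{surface}

\subsection{Tiles and caps}

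A \emph{tile} is an oriented $d$-gon with boundary label $r$ or $r^{-1}$. A \emph{cap} is an oriented disk with boundary label $\gamma_i^{-k}$, for some $i$ and some $k\ge1$. A \emph{diagram} is a closed oriented surface, possibly disconnected, made from finitely many tiles and caps by gluing sides in pairs with inverse labels. Removing an open disk from each cap leaves a surface $S$ with a natural map to $\Sigma$. A vertex of the diagram is \emph{exterior} if it is a corner of a cap, and \emph{interior} otherwise.

\begin{definition}
A diagram is \emph{tight} if $S$ has no closed components and $S\to\Sigma$ is a local homeomorphism at each interior vertex.
\end{definition}

\begin{lemma}\label{tight}
For each admissible surface $S_0$ there is a tight diagram whose surface $S$ is admissible of the same degree and satisfies $-\chi(S)\le-\chi(S_0)$.
\end{lemma}
\begin{proof}
For a compact oriented surface let $\cx$ be $-\chi$ plus twice the number of closed components. Neither compressing a simple closed curve nor discarding a closed component increases $\cx$.

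By transversality we may assume that $S_0$ contains finitely many disjoint tiles whose complement maps to the $1$-skeleton of $\Sigma$. Attach caps along $\partial S_0$. In the complement of the tiles and caps, the preimages of the midpoints of the edges include arcs that pair off all the sides. Compress the boundary of a regular neighborhood of the union of the tiles, caps and arcs, and discard the components containing no tile or cap. This yields a diagram with $\cx(S)\le-\chi(S_0)$.

Among diagrams with these caps, call one \emph{minimal} if it minimizes first $\cx(S)$, which is non-negative, and then the number of tiles. In a minimal diagram $S$ has no closed components.

Suppose two distinct edges with the same label leave a vertex $v$. A \emph{diamond move} cuts along both edges and reglues the four sides the other way. The cycles of corners around the vertices change by two transpositions. The first splits $v$ in two. The second, at the far ends of the edges, either merges two vertices or splits one. If it splits one, then $\chi$ increases by $2$ and at most one closed component appears, which is impossible if the diagram was minimal. If it merges two, then $\chi$ and the components are unchanged. Thus in a minimal diagram the second transposition always merges, and the new diagram is minimal.

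Suppose that tiles labeled $r$ and $r^{-1}$ share an edge in a minimal diagram. They are then mirror images across this edge. If the next pair of corresponding sides are not glued to each other, a diamond move makes them so, and leaves the earlier pairs alone. Continuing around the two tiles produces a spherical component, which is a contradiction. So adjacent tiles have the same label. It follows that the link of each interior vertex $v$ covers the link of the vertex of $\Sigma$, with some number $k(v)\ge1$ of sheets.

Choose a minimal diagram for which $\beta=\sum_v(k(v)-1)$ is least, and suppose $\beta>0$. Subject to this, let the distance in the $1$-skeleton from a vertex $v$ with $k(v)>1$ to the set of exterior vertices be as small as possible. Take an edge from $v$ to a vertex $v'$ closer to that set, take another edge out of $v$ with the same label, and do a diamond move. Splitting $v$ lowers $\beta$ by one. Then $v'$ is merged with another vertex. If the merged vertex is exterior, $\beta$ has decreased. Otherwise $\beta$ has its old value, and the merged vertex has $k>1$ and is closer to the exterior vertices than $v$ was. Both cases contradict our choices. So $\beta=0$.
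\end{proof}

We position $\partial S$ as follows. At each exterior vertex select one corner of a cap. Choose the disk removed from each cap so that its boundary touches the boundary of the cap exactly at the selected corners. Join each unselected corner to $\partial S$ by a short edge, which maps to the vertex of $\Sigma$. Then $S$ has a cell structure whose faces are the tiles, together with one face with at most four sides for each side of a cap. The vertices on $\partial S$ are the $n\ell(t)$ marked points. In particular \emph{every exterior vertex is a marked point}. We call $S$, with this structure, a \emph{tight surface}.

\subsection{Depth}

The \emph{depth} of a vertex of a tight diagram is its distance in the $1$-skeleton from the set of exterior vertices. For $k\ge1$ let $a_k$ be the number of vertices of depth at least $k$.

Suppose there are $F$ tiles. Each interior vertex uses $d$ corners of tiles, so $a_1\le F$. The diagram has at most $n\ell(t)$ exterior vertices, and it has $(dF+n\ell(t))/2$ edges. As $d\ge8$, we get $\chi(S)\le-2F+n\ell(t)/2$. Therefore
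\begin{equation}\label{area}
a_1\le n\ell(t)-\chi(S).
\end{equation}

\begin{lemma}\label{cheeger}
For each potential $V$ there is a constant $C$ such that every tight surface satisfies $a_k\le\ex(S)+C(a_k-a_{k+1})$ for all $k\ge1$.
\end{lemma}
\begin{proof}
Let $U$ be a regular neighborhood of the union of the cells all of whose vertices have depth at least $k$. Let $b$ be the number of edges with exactly one endpoint in $U$, so that $b\le d(a_k-a_{k+1})$. This union has $a_k$ vertices, $(da_k-b)/2$ edges and at most $a_k$ tiles. Hence $\chi(U)\le-2a_k+b/2$.

The curves $\partial U$ cross the $1$-skeleton $b$ times in total, and each crosses at least once. Between crossings they stay in one tile. Mark three points of $\partial U$ near each crossing, label them arbitrarily in $Q$, and slide their images along the crossed edge to its endpoint in $U$. This makes $S'=S-\textnormal{int}(U)$ a marked surface. Its $3b$ new boundary arcs are represented by words of length at most $d$, so $|V|$ is bounded on them by a constant $C_0$. Then
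$$0\le\ex(S')\le\ex(S)+2\chi(U)+3b(1+C_0)\le\ex(S)-4a_k+(4+3C_0)b. \qedhere$$
\end{proof}

Fix a nonzero integral $t\in K$. By Lemma~\ref{tight} there is a sequence of tight surfaces for $t$ with $-\chi(S)/2n\to\scl(t)$. By \eqref{area} we may pass to a subsequence along which all the limits
$$\alpha_k=\lim a_k/n$$
exist and are finite. Call this a \emph{minimizing sequence}. If $V$ calibrates $t$, then $\ex(S)/n\to0$ by \eqref{excess}, and so $\alpha_k\le C(\alpha_k-\alpha_{k+1})$. Consequently
\begin{equation}\label{decay}
\lim_{k\to\infty}\alpha_k=0,\qquad\text{and}\qquad\alpha_k=\alpha_{k+1}\ \text{ implies }\ \alpha_k=0.
\end{equation}
Our goal is to find an integer $R$, independent of $t$, for which $\alpha_R=0$.

\subsection{Fans and tests}

\begin{definition}
Choose an orientation of $\HH$. A \emph{fan} is a sequence $z_1,\dots,z_N$ in $G$, with $N\ge3$, for which there are closed half-planes $H_1,\dots,H_N$ such that
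\begin{enumerate}
\item the $H_i$ have disjoint closures in $\HH\cup S^1$, and are in positive cyclic order;
\item $z_i$ lies in $H_i$, at distance more than $\lambda N$ from $\partial H_i$.
\end{enumerate}
A \emph{test} is a fan together with arbitrary elements $x_1,\dots,x_N\in G$. Its \emph{value} on a function $c:G^3\to\R$ is
$$\sum_{i=1}^N\big(c(1,x_i,z_i)-c(1,x_i,z_{i+1})\big),$$
with indices mod $N$.
\end{definition}

\begin{proposition}\label{oscillation}
Let $c$ be the coboundary of a potential on $G$. Suppose $c$ is harmonic in each variable and is not identically zero. Then, for either orientation of $\HH$, the values of tests on $c$ are unbounded above.
\end{proposition}
\begin{proof}
Suppose the values are at most $C$. Translates of fans are fans, so the same bound holds with any $x\in G$ in place of $1$. Let $f_{x,x'}$ be the boundary function of $c(x,x',\cdot)$.

Run $N$ independent random walks. If their limits are distinct and in positive cyclic order, then their positions at all sufficiently late times form a fan. By Theorem~\ref{poisson}, for all $x,x_1,\dots,x_N$ and $\nu^N$-almost every positively ordered tuple $(\xi_1,\dots,\xi_N)$,
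\begin{equation}\label{variation}
\sum_i\big(f_{x,x_i}(\xi_i)-f_{x,x_i}(\xi_{i+1})\big)\le C.
\end{equation}
Parameterize $S^1$ so that $\nu$ is Lebesgue measure. Averaging over small intervals shows that \eqref{variation} holds for every positively ordered tuple in the conull set of common Lebesgue points of the countably many $f_{x,x'}$.

We have $f_{x,x}=0$. So, letting each $x_i$ be either $x$ or $x'$, we see that $f_{x,x'}$ has bounded variation on this conull set. Hence there is a unique finite signed measure $\mu_{x,x'}$ on $S^1$ such that
$$\mu_{x,x'}\big((\xi,\xi']\big)=f_{x,x'}(\xi)-f_{x,x'}(\xi')$$
for all distinct $\xi,\xi'$ in a conull set. By uniqueness, $\mu_{gx,gx'}=g\mu_{x,x'}$, and $\mu_{x,x'}$ is harmonic in $x$. The function $f_{x,x'}+f_{x',x''}-f_{x,x''}$ is the constant $c(x,x',x'')$, so
$$\mu_{x,x'}+\mu_{x',x''}=\mu_{x,x''}.$$

Inequality \eqref{variation} says that $\sum_i\mu_{x,x_i}(I_i)\le C$ for partitions of $S^1$ into intervals $I_i$ with endpoints in a dense set. By approximation the same holds for all finite Borel partitions. Thus the least upper bound
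$$\pi_x=\sup_{x'\in G}\mu_{x,x'},$$
taken in the lattice of measures, is finite. It is non-negative because $\mu_{x,x}=0$. The identities above give $\pi_{gx}=g\pi_x$ and $\pi_x=\mu_{x,x'}+\pi_{x'}$. In particular $\pi_x$ is harmonic in $x$, so $\pi_1=\frac1d\sum_aa\pi_1$. By Theorem~\ref{poisson}, $\pi_1=\kappa\nu$ for some $\kappa\ge0$. Hence
$$\mu_{x,x'}=\kappa(x\nu-x'\nu).$$

Let $o:(S^1)^3\to\{0,\pm1\}$ be the orientation cocycle, and let $\eu(x,x',z)$ be its integral against $x\nu\times x'\nu\times z\nu$. The function $o(\xi,\xi',\cdot)$ jumps down by $2$ at $\xi$ and up by $2$ at $\xi'$. So the measure attached as above to the boundary function of $\eu(x,x',\cdot)$ is $2(x\nu-x'\nu)$. It follows that $c(x,x',z)-\frac\kappa2\eu(x,x',z)$ does not depend on $z$. It vanishes at $z=x$, and therefore $c=\frac\kappa2\eu$.

For any $\xi\in S^1$, the cocycles $\eu$ and $o(x\xi,x'\xi,z\xi)$ are cohomologous, since both are pullbacks of $o$ under equivariant maps from $G$ to the probability measures on $S^1$. The second represents $\pm2$ times the real Euler class of the action of $G$ on $S^1$. This class is nonzero, as it evaluates to $\pm\chi(\Sigma)$ on $[\Sigma]$; see \cite[\S~6]{Ghys}. But $c$ is the coboundary of an invariant cochain. So $\kappa=0$ and $c=0$, contrary to hypothesis.
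\end{proof}

Next we make this uniform. A potential on $G$ has the form $\psi(x^{-1}y)$, where $\psi$ is an antisymmetric quasimorphism of defect at most $1$. Write $c_\psi$ for its coboundary, and $\bar\psi(g)=\lim\psi(g^k)/k$ for the homogenization of $\psi$. Let $\Psi$ be the set of such $\psi$ for which
\begin{enumerate}
\item $\psi$ vanishes on $\LL$;
\item $c_\psi$ is harmonic in each variable;
\item $\sum t_i\bar\psi(g_i)\ge\sigma$ for some vertex $t$ of the polytope $K\cap\{\ell=1\}$.
\end{enumerate}
We have $|\psi(g)|\le|g|$ and $|\bar\psi(g)-\psi(g^k)/k|\le1/k$. So $\Psi$ is compact in the topology of pointwise convergence.

No $\psi\in\Psi$ has $c_\psi=0$, since a homomorphism satisfying (1) violates (3). The value of a test on $c_\psi$ is continuous in $\psi$. By Proposition~\ref{oscillation} and compactness, there is a \emph{finite} set of tests such that, for each $\psi\in\Psi$ and each orientation, some test in the set with that orientation has value greater than $5$ on $c_\psi$.

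\begin{notation}\label{L}
Fix such a finite set. Let $L$ be an integer that bounds $N$, $|x_i|$ and $|z_i|$ for all its tests.
\end{notation}

\begin{lemma}\label{uniform}
Let $V$ calibrate a nonzero integral $t\in K$, and extend $V$ as in Lemma~\ref{extension}. For each orientation, one of the fixed tests has value greater than $5$ on $c$.
\end{lemma}
\begin{proof}
Let $q$ be the initial vertex of the $i$th circle. The path from $(1,q)$ to $(g_i^k,q)$ that reads $\gamma_i^k$ has $k\ell_i$ edges. Since $|c|\le1$,
$$V\big((1,q),(g_i^k,q)\big)\ge kV([\gamma_i])-k\ell_i.$$
By invariance and $|c|\le 1$, the left side differs from $V(1,g_i^k)$ by at most $2$. Let $\psi$ be $V(1,\cdot)|_G$ minus the homomorphism that agrees with it on $\LL$. Then $c_\psi=c$ on $G^3$. As $\sum t_ig_i$ is null-homologous, Lemmas~\ref{fill} and~\ref{sigma} give
$$\sum t_i\bar\psi(g_i)\ge V([t])-\ell(t)=4\,\scl(t)\ge\sigma\ell(t).$$
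By linearity (3) holds at some vertex, so $\psi\in\Psi$.
\end{proof}

\subsection{Walking to the boundary}

In this subsection $t$ and $V$ are as in Lemma~\ref{uniform}, and $S$ is a tight surface for $t$. For each orientation we choose one test as in that lemma.

Exactly one edge with each label leaves an interior vertex $v$. So random letters determine a walk $v=v_0,v_1,\dots$ in $S$, which we stop at the first time $\tau$ that it reaches an exterior vertex. Write $\P_v$ and $\E_v$ for probability and expectation. Since the diagram is finite, $\E_v\tau<\infty$. Reversing paths shows that
$$p_k(u,v)=\P_u(k<\tau,\ v_k=v)$$
is symmetric in the interior vertices $u$ and $v$. From depth at most $j$, the walk stops within $j$ steps with probability at least $d^{-j}$. Hence for all $u$,
\begin{equation}\label{shallow}
\sum_{k\ge0}\ \sum_{\depth(v)\le j}p_k(u,v)\le d^j\sum_{k\ge0}\P_u(k<\tau\le k+j)\le jd^j.
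\end{equation}

Let $D\subset\HH$ be a closed round disk centered at $1$ whose interior contains all edge paths of length at most $L$ from $1$. Let $L_1$ be an integer greater than $d$ times the number of tiles of $\HH$ that meet $D$.

Suppose $\depth(v)\ge L_1$. Choose a lift $\til v\in\til S$, and the lift $\til S\to\HH$ that sends $\til v$ to $1$. Lift a radius of $D$ starting from $\til v$. By the choice of $L_1$, every tile that the lift enters has only interior vertices, so the map is a local homeomorphism near that tile and the lift can be continued. Lifting all radii gives a disk $\til D$ in the interior of $\til S$ that maps homeomorphically to $D$. Orient $\HH$ so that this homeomorphism preserves orientation, and let $(x_i,z_i)$ be the chosen test for that orientation.

Run independent random walks in $G$ from $z_1,\dots,z_N$. Lift the $i$th walk to $\til S$, starting in $\til D$, until it first reaches an exterior vertex $y_i$. This is a marked point, so it determines an element of $X$. Write $\bar y_i\in G$ for its first coordinate, which is the position of the walk at that time.

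Let $\F$ be the event that for every $i$, the $i$th walk stays in $H_i$. By Lemma~\ref{escape}, $\F$ fails with probability at most $1/N$. Suppose $\F$ occurs, and consider the part of each lifted walk after its last point in $\til D$. These $N$ paths are disjoint, because their images lie in the disjoint convex sets $H_i$. They leave $\partial\til D$ in positive cyclic order. By planarity of $\til S$, their endpoints $y_1,\dots,y_N$ form a polygon. Define
$$s(v)=\E\big[\slack(y_1,\dots,y_N)\,;\,\F\big],$$
the expectation restricted to the event $\F$. Put $s(v)=0$ at interior vertices of depth less than $L_1$.

The slack involves the points $y_i\in X$, whereas harmonicity concerns the points $\bar y_i\in G$. To compare them, define for $q\in Q$ and $g\in G$
$$h_q(g)=c\big(g,1,(1,q)\big),\qquad \eta(g)=\max_{q\in Q,\ |x|\le L}|h_q(gx)-h_q(g)|.$$
Each $h_q$ is harmonic with $|h_q|\le1$. By \eqref{cocycle} and invariance, for $y=(\bar y,q)\in X$ and $|x|\le L$ we have
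\begin{equation}\label{compare}
|c(1,x,\bar y)-c(1,x,y)|=|h_q(\bar y^{-1}x)-h_q(\bar y^{-1})|\le\eta(\bar y^{-1}).
\end{equation}
For any interior vertex $v$ put $\err(v)=\E_v\,\eta(w_\tau^{-1})$.

\begin{lemma}\label{local}
If $\depth(v)\ge L_1$, then $s(v)\ge1-2Ld^L\,\err(v)$.
\end{lemma}
\begin{proof}
On $\F$, identity \eqref{cocycle} and the bound $c\le1$ give
\begin{align*}
\sum_i\big(c(1,x_i,y_i)-c(1,x_i,y_{i+1})\big)&\le\sum_i\big(1-c(1,y_i,y_{i+1})\big)\\
&=N-\sum_iV(y_i,y_{i+1})=2+\slack(y_1,\dots,y_N).
\end{align*}
Off $\F$ the left side is at most $2N$. So its expectation is at most $4+s(v)$.

By optional stopping, $c(1,x,z_i)=\E\,c(1,x,\bar y_i)$ for all $x\in G$. With probability at least $d^{-L}$, the walk from $\til v$ begins with a shortest word for $z_i$. Therefore $\E\,\eta(\bar y_i^{-1})\le d^L\err(v)$. By \eqref{compare}, the value of the test is at most $4+s(v)+2Nd^L\err(v)$. But this value exceeds $5$.
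\end{proof}

We do not control $\err$ at an individual vertex. However, it is small on average along a long walk, at a rate independent of $V$. Put $J=|Q|L^2d^L$.

\begin{lemma}\label{error}
For every interior vertex $u$ and every $\epsilon>0$,
$$\E_u\sum_{k<\tau}\err(v_k)\le\epsilon\,\E_u\tau+20J^3\epsilon^{-6}.$$
\end{lemma}
\begin{proof}
An element of length $l$ equals $w_l$ with probability at least $d^{-l}$, so
$$\eta(g)^2\le\sum_{q\in Q}\sum_{l=1}^Ld^l\,\E\big(h_q(gw_l)-h_q(g)\big)^2.$$
Since $h_q(gw_k)$ is a martingale bounded by $1$,
$$\sum_{k\ge0}\E\big(h_q(gw_{k+l})-h_q(gw_k)\big)^2=\sum_{k\ge0}\big(\E\,h_q(gw_{k+l})^2-\E\,h_q(gw_k)^2\big)\le l.$$
Thus $\E\sum_k\eta(gw_k)^2\le J$ for every $g\in G$. Let $Z=\sum_{k\ge0}\eta(w_k)^2$. As in Khas'minskii's lemma, we bound $Z^3$ by six times the sum over $k_1\le k_2\le k_3$ and apply the Markov property at $k_2$ and then $k_1$. This gives $\E Z^3\le6J^3$.

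Continue the sequence of letters past time $\tau$, and set
$$Y_j=\sum_{k<j}\eta(w_j^{-1}w_k)\le2j.$$
By the Markov property, the left side of the lemma equals $\E_uY_\tau$. Reading the first $j$ letters backwards and inverting them shows that $Y_j$ has the same law as $\sum_{k=1}^j\eta(w_k)$. This sum is at most $\sqrt{jZ}$ by Cauchy--Schwarz. Hence
$$\P(Y_j>\epsilon j)\le\P(Z>\epsilon^2j)\le6J^3\epsilon^{-6}j^{-3},$$
and so
$$\E_uY_\tau\le\epsilon\,\E_u\tau+\sum_{j\ge1}2j\,\P(Y_j>\epsilon j)\le\epsilon\,\E_u\tau+2\pi^2J^3\epsilon^{-6}.\qedhere$$
\end{proof}

Now set
\begin{equation}\label{R}
\epsilon=\frac1{4Ld^L},\qquad R=2\big(1+L_1d^{L_1}+10J^3\epsilon^{-7}\big).
\end{equation}
The integer $R$ depends on $\Gamma$, but not on $t$, $V$ or $S$.

\begin{lemma}\label{lower}
We have $a_R-a_{R+1}\le Rd^R\sum_vs(v)$.
\end{lemma}
\begin{proof}
Let $u$ have depth $R$, so that $R\le\E_u\tau<\infty$. Sum Lemma~\ref{local} along the walk from $u$. By \eqref{shallow} and Lemma~\ref{error},
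$$\sum_{k,v}p_k(u,v)s(v)\ge\E_u\tau-L_1d^{L_1}-\frac1{2\epsilon}\big(\epsilon\,\E_u\tau+20J^3\epsilon^{-6}\big)\ge1.$$
Now sum over the $a_R-a_{R+1}$ choices of $u$, use $p_k(u,v)=p_k(v,u)$, and apply \eqref{shallow} with $j=R$.
\end{proof}

\begin{lemma}\label{upper}
Along a minimizing sequence, $\frac1n\sum_vs(v)\to0$.
\end{lemma}
\begin{proof}
Fix $T\ge1$. Define $s_T(v)$ in the same way as $s(v)$, but restrict further to the event that all $N$ lifted walks stop within $T$ steps. We claim that
\begin{equation}\label{packing}
\sum_vs_T(v)\le d^{2T+2L+1}\,\ex(S).
\end{equation}
Both sides add over components and multiply by the degree under finite covers. For an interior vertex $\til v$, let $\Lambda(\til v)$ be the union of the edge paths from $\til v$ of length at most $T+L$ whose vertices, except possibly the last, are interior. This is a finite graph. Free groups are residually finite, so after passing to a finite cover we may assume that every $\Lambda(\til v)$ embeds in $S$. Call the image $\Lambda(v)$.

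Interior vertices have degree $d$. So we can color them with $d^{2T+2L+1}$ colors in such a way that $\Lambda(v)$ and $\Lambda(v')$ share no interior vertex when $v\ne v'$ have the same color. They then share no edge either.

Fix a color, and sample the $N$ walks at each vertex $v$ of that color with depth at least $L_1$. If the outcome at $v$ contributes to $s_T(v)$, then $\Lambda(v)$ contains a tree whose leaves are the images of $y_1,\dots,y_N$ and whose other vertices are interior. The trees for different $v$ meet only at leaves. Thicken each tree slightly, tapering at the leaves. This gives disks as in Lemma~\ref{disjoint}, so the slacks of these polygons sum to at most $\ex(S)$. Taking expectations and summing over colors proves \eqref{packing}.

Slack is at most $2L$, and each of the $N$ walks lasts more than $T$ steps with probability at most $d^L\P_v(\tau>T)$. Hence
$$s(v)\le s_T(v)+2L^2d^L\,\P_v(\tau>T).$$
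For any $j\ge1$,
$$\sum_v\P_v(\tau>T)\le\frac1T\sum_{k<T}\sum_{v,v'}p_k(v,v')\le\frac{a_1jd^j}T+a_j.$$
Here we used \eqref{shallow} for the terms with $\depth(v')\le j$, and $\sum_vp_k(v,v')\le1$ for the others. Since $\ex(S)/n\to0$, we obtain
$$\limsup\frac1n\sum_vs(v)\le2L^2d^L\Big(\frac{\alpha_1jd^j}T+\alpha_j\Big).$$
Let $T\to\infty$ and then $j\to\infty$, and use \eqref{decay}.
\end{proof}

Lemmas~\ref{lower} and~\ref{upper} show that $\alpha_R=\alpha_{R+1}$. By \eqref{decay} we have reached our goal.

\begin{proposition}\label{depth}
For every nonzero integral $t\in K$, and every minimizing sequence for $t$, we have $a_R/n\to0$.
\end{proposition}

\subsection{Polyhedral norm}

Let $\T$ be the set of triangles whose three $G$-coordinates are pairwise within word distance $2R+d$. This set is finite, and does not depend on $t$.

\begin{proposition}\label{LP}
For all $t\in K$,
\begin{equation}\label{program}
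4\,\scl(t)+\ell(t)=\min\big\{|\omega| : \omega\in\R_{\ge0}^{\T},\ \partial\omega=[t]\big\}.
\end{equation}
\end{proposition}
\begin{proof}
First let $t$ be integral and nonzero, and let $S$ belong to a minimizing sequence. At each interior vertex choose an edge leading to a vertex of smaller depth. These edges form a forest, each tree of which contains exactly one exterior vertex. Collapse each tree to that vertex. We get a cell structure on $S$ whose vertices are the marked points, and whose faces have between $1$ and $d$ sides.

The edge of a monogon does not lie in $\partial S$, and the face on its other side is not a monogon, since $S$ has no disk or sphere components. Deleting that edge removes the monogon and shortens the neighboring face by one side. Repeat until no monogons remain.

A bigon contributes zero to $A$. Cut each face with $k\ge3$ sides into $k-2$ triangles. This gives a weight $\omega_S$ with $\partial\omega_S=n[t]$, and Euler's formula gives $|\omega_S|=n\ell(t)-2\chi(S)$.

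In $\til S$, each vertex has been moved along a path whose length is its depth. So a face with no corner of depth at least $R$ contributes only triangles in $\T$. There are at most $da_R$ other faces, and they contribute at most $d^2a_R$ triangles. Let $\omega_S'$ be the part of $\omega_S$ supported on $\T$. By Proposition~\ref{depth},
$$\partial(\omega_S'/n)\to[t]\qquad\text{and}\qquad|\omega_S'/n|\to4\,\scl(t)+\ell(t).$$
A subsequence of the $\omega_S'/n$ converges in the finite dimensional space $\R^\T$. Its limit is feasible for \eqref{program}, with mass equal to the left side. No feasible weight has smaller mass, by Lemma~\ref{fill}.

By homogeneity \eqref{program} holds at all rational points of $K$. The right side is the value of a rational linear program whose constraints depend linearly on $t$. Its domain is therefore a closed polyhedral cone, on which it is the maximum of finitely many rational linear functions. So this domain contains $K$, and \eqref{program} holds on $K$ by continuity.
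\end{proof}

We can now prove the main result, apart from the algorithm.

\begin{proof}[Proof of the Surface Rationality Theorem, parts (1)--(3)]
A nontrivial element of $[G,G]$ is the case $m=1$. A nonzero rational chain has a multiple of the form $\sum t_ig_i$, with the $g_i$ independent and the $t_i$ positive integers. In both cases $\Fill(t)$ is attained, by Proposition~\ref{LP}. Lemma~\ref{fill} then provides an extremal surface. This proves (2), and hence (1).

A finite dimensional rational subspace of $B_1^H(G)$ consists of null-homologous combinations of some independent $g_1,\dots,g_m$. The space of all such combinations is covered by the $2^m$ cones $K$ obtained by replacing some of the $g_i$ with their inverses. By Proposition~\ref{LP}, $\scl$ is piecewise rational linear on each cone. Since $\scl$ is convex, (3) follows.
\end{proof}

\subsection{Other groups}

Following \cite{Cal_rational}, call a group PQL if $\scl$ is piecewise rational linear on its space $B_1^H$.

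\begin{remark}
A free group of finite rank $k\ge2$ is a retract of the surface group of genus $k$. Homomorphisms do not increase $\scl$, so the inclusion preserves $\scl$ of chains. The retraction takes an extremal surface for such a chain to an extremal surface in the free group. In this way our theorem recovers all four parts of the Rationality Theorem of \cite{Cal_rational}.
\end{remark}

\begin{corollary}
The following groups are PQL: finitely generated Fuchsian groups; fundamental groups of closed hyperbolic $2$-orbifolds, orientable or not; and fundamental groups of closed $3$-manifolds with $\HH\times\R$ geometry.
\end{corollary}
\begin{proof}
By \cite[\S~3.5]{Cal_rational}, a group with a PQL subgroup of finite index is PQL. Each group on the list has a subgroup of finite index that is free, or is a surface group $G$ as above, or has the form $G\times\Z$. A homogeneous quasimorphism is additive on commuting elements. On $G\times\Z$ it is therefore the sum of a homomorphism and a quasimorphism pulled back from $G$. By Bavard duality, the projection to $G$ preserves $\scl$ of null-homologous chains. So $G\times\Z$ is PQL.
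\end{proof}

Proposition~\ref{oscillation} uses the fact that $c$ is a coboundary, and its conclusion fails for the Euler cocycle. So our argument does not apply as it stands to central extensions of $G$ with nonzero Euler class.

\begin{question}
Is the fundamental group of the unit tangent bundle of $\Sigma$ PQL?
\end{question}

\section{Computing stable commutator length}\label{algorithm}

It remains to prove part (4) of the theorem. The group $G$, and with it the integer $\lambda$, is fixed. The word, conjugacy and root problems in $G$ are solvable. So we can write the given chains in terms of an independent family, and treat the resulting cones $K$ one at a time. The only constant that was not obtained explicitly is $L$, which came from compactness.

\begin{lemma}\label{effective}
A finite set of tests as in Notation~\ref{L} can be computed from $\Gamma$.
\end{lemma}
\begin{proof}
The points of $G\subset\HH$ have algebraic coordinates. The conditions on the half-planes of a fan are open, so we may restrict to half-planes with rational endpoints in the upper half-plane model. Hence the tests can be enumerated. Compute $\sigma$ by Lemma~\ref{sigma}.

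Fix an orientation, and a vertex $t$ of $K\cap\{\ell=1\}$. Consider the following conditions on real unknowns $\psi(g)$, one for each $g\in G$:
\begin{enumerate}
\item $\psi(g^{-1})=-\psi(g)$ and $|\psi(g)|\le|g|$ for all $g$, and $\psi$ vanishes on $\LL$;
\item $|c_\psi|\le1$, and $c_\psi$ is harmonic in each variable;
\item $\sum_it_i\big(\psi(g_i^k)+1\big)\ge k\sigma$ for all $k\ge1$;
\item every test with the given orientation has value at most $5$ on $c_\psi$.
\end{enumerate}
This is a recursively enumerable list of non-strict rational linear inequalities, each involving finitely many unknowns. Given (1) and (2), condition (3) is equivalent to $\sum t_i\bar\psi(g_i)\ge\sigma$. So the list has no solution, by Proposition~\ref{oscillation}. By compactness of $\prod_g[-|g|,|g|]$, some finite initial segment already has no solution. We find one by checking successive initial segments with linear programming.

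Every $\psi$ satisfying (1)--(3) gives a value greater than $5$ to one of the tests appearing in this segment. Take the union of these sets of tests over both orientations and all vertices $t$.
\end{proof}

The algorithm is now as follows. Compute $L$ by Lemma~\ref{effective}, then $L_1$, and then $R$ by \eqref{R}. List the triangles in $\T$. Solve the linear program \eqref{program} with $t$ as a parameter, for instance by Fourier--Motzkin elimination. The output is a finite list of rational linear functions whose maximum is $\scl$ on $K$. Doing this for each cone determines the linear pieces of $\scl$ on the given subspace, and completes the proof of the Surface Rationality Theorem.

For a rational chain, gluing up an optimal weight as in Lemma~\ref{fill} produces an extremal surface explicitly. The constant $R$ is very large, and we make no claim that the algorithm is practical.

\end{document}
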